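\documentclass[10pt,reqno]{amsart}
\usepackage{amsopn,amssymb,enumerate,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}

\subjclass[2020]{Primary 11G20, 11R37; Secondary 11R45, 20E18.}

\begin{document}

\title[Class field towers with polynomially many split places]{Infinite class field towers with polynomially many split places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct infinite unramified Galois extensions of global fields, in every characteristic, in which at least $x^{1/8-o(1)}$ places of norm at most $x$ split completely.
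  For $x$ in a set of upper logarithmic density one the exponent rises to $1/4$, which is half of what Ihara's inequality permits.
  The construction is unconditional.
  When $q$ is an eighth power, it gives a single tower of curves over $\FF_q$ whose ratio of points to genus over $\FF_{q^n}$ is at least $q^{n/8-o(n)}$ for all $n$ at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be an infinite Galois extension of a global field which is unramified everywhere.
Write $\pi_{L/K}(x)$ for the number of finite places $v$ of $K$ of norm $Nv \leq x$ that split completely in $L$.
Ihara \cite{Ihara} proved that
\[
  \sum_{v \text{ split}} \frac{\log Nv}{Nv^{1/2}-1} < \infty ,
\]
assuming the generalized Riemann hypothesis if $K$ is a number field.
Hence $\pi_{L/K}(x) = o(x^{1/2})$.
He asked how large the set of split places can really be.

For function fields this is a question about curves with many points.
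An infinite tower $\cdots \to X_1 \to X_0$ of \'etale covers of smooth, projective, geometrically irreducible curves over $\FF_q$, with $g(X_0) \geq 2$, has a limit
\[
  \lambda(q^n) = \lim_{j \to \infty} \frac{\#X_j(\FF_{q^n})}{g(X_j)-1}
\]
over each extension of the ground field.
Every completely split place of degree $n$ contributes to $\lambda(q^n)$, and the Drinfeld-Vl\u{a}du\c{t} bound \cite{DV} says that $\lambda(q^n) \leq q^{n/2}-1$.

Forcing places to split is a standard source of good curves.
Lauter \cite{Lauter} identified the Deligne-Lusztig curves as ray class fields in which all rational places but one split.
Skabelund \cite{Skabelund} obtained maximal covers of the Suzuki and Ree curves in which all points of degree 4 or 6, respectively, split once the constants are enlarged.
These covers are finite, and each is adapted to one field.
The usual infinite class field towers are likewise built for one field $\FF_{q^n}$ chosen in advance \cite{LM}, and in a large class of recursive towers only one degree can contribute to the limits \cite{HP}.
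Towers to which finitely many prescribed degrees contribute are constructed in \cite{Lebacque} and \cite{HST}.

It was not known until 2019 that the set of split places can be infinite.
This was proved for number fields by Hajir, Maire and Ramakrishna \cite{HMR}, who kill one Frobenius element at each large depth of the Zassenhaus filtration of a Golod-Shafarevich group; see also \cite{HM}.
Their theorem gives no rate of growth for $\pi_{L/K}(x)$.

In this paper we show that the growth can be polynomial.
In every characteristic, and with no unproved hypothesis, we find an extension $L/K$ as above with
\[
  \liminf_{x \to \infty} \frac{\log \pi_{L/K}(x)}{\log x} \geq \frac 18,
  \qquad
  \limsup_{x \to \infty} \frac{\log \pi_{L/K}(x)}{\log x} \geq \frac 14 .
\]
In the same way, every curve over $\FF_q$ with a rational point and a class group of large 2-rank is the base of an \'etale tower satisfying $\lambda(q^{8n}) \geq q^{n-o(n)}$.
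Thus one tower can stay within a fixed power of the Drinfeld-Vl\u{a}du\c{t} bound over all large extensions of $\FF_{q^8}$.
We do not reach Ihara's exponent $1/2$.

The proof compares two rapidly growing sequences attached to the Frattini series $\Phi^j(G)$ of the Galois group $G$ of a 2-class field tower.
The first is the index $I_j$ of $\Phi^j(G)$, which measures how rarely a Frobenius element lies in that subgroup.
The second is a number $M_j$ such that, for all $j$ together, any $M_j$ elements of $\Phi^{j+1}(G)$ can be killed without making $G$ finite.
Both are towers of exponentials, and $M_{j+1}$ eventually exceeds every power of $I_j$.
So the depth at which Frobenius elements of a given norm are plentiful is at most three steps short of the depth at which all of them can be killed.
Passing to eighth powers covers these three steps, and a cyclic base change of degree 8 then turns residue degree 8 into complete splitting.

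Killing powers of elements in a Golod-Shafarevich group goes back to Golod and to Wilson \cite{Wilson}, and is applied to Frobenius elements, with unbounded exponents, in \cite{HMR}.
Our group-theoretic tools are the weight functions of Ershov and Jaikin-Zapirain \cite{EJ} \cite{Ershov}, together with their weighted Schreier formula and their device of contracting a weight after passing to an open subgroup.

The paper is arranged as follows.
Section \ref{sec weights} contains the facts about weights that we need.
In section \ref{sec group} we use them to prove a Golod-Shafarevich criterion allowing $M_j$ relations in $\Phi^{j+1}$.
In section \ref{sec tower} we apply this criterion to Frobenius elements, and in section \ref{sec split} we deduce the results stated above.

\section{Weights on Free Pro-2 Groups}\label{sec weights}

The material of this section is adapted from \cite{EJ}.
We need it only for the prime 2, where the proofs are short enough to give in full.
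All subgroups are closed, and $[f,g] = f^{-1}g^{-1}fg$.
We write $\Phi(G)$ for the Frattini subgroup of a pro-2 group $G$, and put $\Phi^0(G) = G$ and $\Phi^{j+1}(G) = \Phi(\Phi^j(G))$.

Let $F$ be a free pro-2 group with a finite basis $B$.
The completed group algebra $\FF_2[[F]]$ is the ring of noncommutative power series in the variables $u_b = b-1$, for $b \in B$.
Choose numbers $w(b) \in (0,1)$, and give the monomial $u_{b_1}\cdots u_{b_k}$ the weight $w(b_1)\cdots w(b_k)$.
Only finitely many monomials have weight above a given positive number.
Let $\|\alpha\|$ be the largest weight of a monomial occurring in the series $\alpha$, with $\|0\| = 0$, and set $w(f) = \|f-1\|$ for $f \in F$.
We call $w$, together with the basis $B$, a \emph{weight} on $F$.
The norm $\|\cdot\|$ is ultrametric and submultiplicative, so
\begin{equation}\label{basic}
  w(fg) \leq \max\{w(f),w(g)\}, \quad w(f^{-1}) = w(f), \quad w([f,g]) \leq w(f)w(g) .
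\end{equation}
For a finite set $T \subset F$ put $w(T) = \sum_{t \in T} w(t)$, and write $|w| = w(B)$.
If $A$ is the normal closure of a finite subset of $F$, its \emph{cost} is
\[
  \rho_w(A) = \inf \{ w(T) : T \text{ is finite and has normal closure } A \text{ in } F \} .
\]
We use the cost only for such subgroups.
Clearly $\rho_w(AA') \leq \rho_w(A) + \rho_w(A')$.

\begin{lemma}\label{contract}
  Let $w$ be a weight on $F$.
  \begin{enumerate}[(i)]
    \item Let $a \neq b$ be elements of $B$ with $w(a) \leq w(b)$.
    Replacing $b$ by $ba$, with the weight $w(b)$, does not change the function $w$.
    \item For $0 < c \leq 1$, let $cw$ be the weight with the values $c \cdot w(b)$ on $B$.
    Then $|cw| = c|w|$ and $\rho_{cw}(A) \leq c\rho_w(A)$.
    If $A \subset \Phi(F)$, then $\rho_{cw}(A) \leq c^2\rho_w(A)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By \eqref{basic}, each new variable in (i) has old norm at most its new weight.
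  So the old norm of any series is at most its new norm.
  The reverse inequality follows in the same way from $b = (ba)a^{-1}$.

  In (ii), the weight of a monomial of degree $k$ is multiplied by $c^k$.
  The series $f-1$ has no constant term, and it has no linear term if $f \in \Phi(F)$.
\end{proof}

For $a \in B$, let $\chi_a \colon F \to \ZZ/2\ZZ$ be the character that is nonzero on $a$ and zero on the rest of $B$.
By Schreier's theorem, its kernel is free on
\[
  B' = \{a^2\} \cup \{ b,\ [b,a] : b \in B,\ b \neq a \} .
\]
Let $w'$ be the weight on $\ker \chi_a$ with the values $w(a)^2$, $w(b)$ and $w(a)w(b)$ on these elements.

\begin{lemma}\label{index2}
  We have $|w'| - 1 = (1+w(a))(|w|-1)$.
  If $A$ is normal in $F$ and contained in $\ker \chi_a$, then $\rho_{w'}(A) \leq (1+w(a))\rho_w(A)$.
\end{lemma}

\begin{proof}
  The first formula follows from $|w'| = w(a)^2 + (1+w(a))(|w|-w(a))$.

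  We claim that $w'(f) \leq w(f)$ for $f \in \ker \chi_a$.
  Up to monomials of smaller weight, the variables attached to $a^2$, $b$ and $[b,a]$ expand in $\FF_2[[F]]$ as
  \[
    u_a^2, \qquad u_b, \qquad u_au_b + u_bu_a .
  \]
  Suppose that $w'(f) = s > 0$, and let $m_1,\ldots,m_k$ be the monomials of weight $s$ in the expansion of $f-1$ with respect to $B'$.
  The part of weight $s$ in the expansion with respect to $B$ is found by substituting the displayed polynomials into $m_1 + \cdots + m_k$.
  Order the monomials of $\FF_2[[F]]$ by degree and then lexicographically, with $u_a$ as the largest letter.
  The largest monomial arising from $m_i$ is obtained by substituting the words $u_au_a$, $u_b$ and $u_au_b$.
  None of these words is a prefix of another, so distinct $m_i$ have distinct largest monomials.
  The greatest of them cannot cancel, and therefore $w(f) \geq s$.

  Now let $T$ have normal closure $A$ in $F$.
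  Then $T' = T \cup \{[t,a] : t \in T\}$ has normal closure $A$ in $\ker \chi_a$.
  By the claim and \eqref{basic}, $w'(T') \leq (1+w(a))w(T)$.
\end{proof}

\begin{proposition}\label{descent}
  Let $w$ be a weight on $F$, let $A$ be the normal closure of a finite set, and put $F' = \Phi(F)A$.
  Then there are a weight $w'$ on $F'$ and a number $Q$ with
  \[
    2^{|w| - \rho_w(A)} \leq Q \leq [F:F']
  \]
  such that $|w'| - 1 = Q(|w|-1)$, and $\rho_{w'}(A') \leq Q\rho_w(A')$ whenever $A'$ is normal in $F$ and contained in $F'$.
\end{proposition}

\begin{proof}
  List $B$ in order of increasing weight.
  Let $Z$ consist of those elements whose image in the vector space $F/F'$ is not in the span of the images of their predecessors.
  Then $Z$ gives a basis of $F/F'$.
  Every other element of $B$ can be moved into $F'$ by multiplying it by earlier elements of $Z$.
  By Lemma \ref{contract}(i) we may therefore assume that $B \setminus Z \subset F'$.
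  Then $F'$ is the intersection of the kernels of the $\chi_a$ with $a \in Z$, and the image of $A$ in $F/\Phi(F)$ is the span of $B \setminus Z$.

  Let $T$ be a finite set with normal closure $A$, so that $T$ spans this image.
  If $w(t) \leq s < w(b)$, then $u_b$ does not occur in $t-1$, that is, $\chi_b(t) = 0$.
  Projecting onto the coordinates $b \in B \setminus Z$ with $w(b) > s$, we find that
  \[
    \#\{ b \in B \setminus Z : w(b) > s \} \leq \#\{ t \in T : w(t) > s \} .
  \]
  Integration over $s > 0$ gives $w(B \setminus Z) \leq w(T)$.
  Hence $w(Z) \geq |w| - \rho_w(A)$.

  Apply Lemma \ref{index2} to the elements of $Z$ one after another.
  After each step the unused elements of $Z$ belong to the new basis with their old weights, and their characters restrict to the corresponding characters of the new basis.
  So we arrive at a weight $w'$ on $F'$ with the required properties for $Q = \prod_{a \in Z}(1+w(a))$.
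  Since $2^s \leq 1+s \leq 2$ for $0 \leq s \leq 1$, we have $2^{w(Z)} \leq Q \leq 2^{\#Z}$.
\end{proof}

\section{The Group $\Gamma$}\label{sec group}

Fix an integer $d \geq 500$, and define an increasing sequence of real numbers by
\[
  M_0 = \frac d8 - 1, \qquad M_{j+1} = 2^{M_j/2} .
\]
Let $F$ be a free pro-2 group of rank $d$.
Choose subsets $R_j \subset \Phi^{j+1}(F)$ for $j \geq 0$, with
\[
  \#R_0 \leq 2d, \qquad \#R_j \leq M_j \quad (j \geq 1) ,
\]
and let $\Gamma$ be the quotient of $F$ by the normal closure of their union.

\begin{theorem}\label{infinite}
  The group $\Gamma$ is infinite.
\end{theorem}

The idea is to alternate Proposition \ref{descent} with a contraction by $Q^{-1/2}$.
Together these multiply the excess of generators over relations by about $Q^{1/2}$, but do not increase the cost of a relation that still lies in the Frattini subgroup.

\begin{proof}
  Write $\langle r \rangle$ for the normal closure in $F$ of an element $r$, and $N_j$ for that of $R_0 \cup \cdots \cup R_j$.
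  Put $F_0 = F$ and $F_{j+1} = \Phi(F_j)N_j$.
  By induction, $F_j$ is an open normal subgroup of $F$ containing $\Phi^j(F)$.
  Hence
  \begin{equation}\label{deep}
    \langle r \rangle \subset \Phi(F_j) \qquad \text{for } r \in R_k,\ k \geq j .
  \end{equation}
  It follows that each $F_j$ contains all of the sets $R_k$, and that $F_{j+1} \subset F_j$.
  So it is enough to show that these last inclusions are strict.

  We construct weights $w_j$ on $F_j$ such that
  \begin{align}
    |w_j| - 1 - \rho_{w_j}(N_j) &\geq M_j, \label{inv1}\\
    \rho_{w_j}(\langle r \rangle) &\leq 1 \qquad \text{for } r \in R_k,\ k > j . \label{inv2}
  \end{align}
  Let $w_0$ have the value $1/4$ on a basis of $F$.
  The elements of $R_0$ then have weight at most $1/16$, so the left side of \eqref{inv1} is at least $d/4 - 1 - d/8 = M_0$.
  Condition \eqref{inv2} holds because every element has weight less than 1.

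  Suppose that $w_j$ is given, and apply Proposition \ref{descent} to $F_j$ with $A = N_j$.
  This yields a weight $w'$ on $F_{j+1}$ and a number $Q \geq 2^{M_j} = M_{j+1}^2$ with
  \[
    |w'| - \rho_{w'}(N_j) \geq QM_j,
    \qquad
    \rho_{w'}(\langle r \rangle) \leq Q \quad \text{for } r \in R_k,\ k > j .
  \]
  In particular $[F_j:F_{j+1}] \geq Q > 1$.
  Set $w_{j+1} = Q^{-1/2}w'$.
  By \eqref{deep} and the last part of Lemma \ref{contract}(ii), we have $\rho_{w_{j+1}}(\langle r \rangle) \leq 1$ for all $r \in R_k$ with $k \geq j+1$.
  This gives \eqref{inv2} for $j+1$, and it also shows that the relations in $R_{j+1}$ cost at most $M_{j+1}$ in total.
  Therefore
  \begin{align*}
    |w_{j+1}| - 1 - \rho_{w_{j+1}}(N_{j+1})
    &\geq Q^{1/2}M_j - 1 - M_{j+1} \\
    &\geq M_{j+1}(M_j - 2)
    \geq M_{j+1} .
  \end{align*}
  This is \eqref{inv1} for $j+1$, so the induction continues.
\end{proof}

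The next lemma says that the sequence $M_j$ is only one step behind the indices of the Frattini series.

\begin{lemma}\label{growth}
  Let $G$ be a quotient of $F$, and put $I_j = [G:\Phi^j(G)]$.
  Then for all $j \geq 0$,
  \[
    \log_2 I_{j+1} \leq (d+1)I_j, \qquad \log M_{j+2} \geq 2I_j^3 .
  \]
\end{lemma}

\begin{proof}
  The group $\Phi^j(G)$ is generated by at most $dI_j$ elements, so $I_{j+1} \leq I_j2^{dI_j}$.
  This gives the first inequality.
  We claim that $M_{j+1} \geq (2dI_j)^3$.
  For $j = 0$ this reads $2^{d/16 - 1/2} \geq 8d^3$, which holds for $d \geq 500$.
  If it holds for $j$, then
  \[
    \log_2 M_{j+2} = \frac 12 M_{j+1} \geq 4d^3I_j^3 \geq 3\log_2(2d) + 3(d+1)I_j \geq 3\log_2(2dI_{j+1}) .
  \]
  This proves the claim for $j+1$, and the second inequality along with it.
\end{proof}

\section{The Tower $L$}\label{sec tower}

In this section $K$ is either a number field, or the function field of a curve $X/\FF_q$ with a chosen rational point $\infty$.
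Let $\Omega$ be the maximal unramified Galois pro-2 extension of $K$ in which the archimedean places, respectively the place $\infty$, split completely.
In the second case $\Omega$ has constant field $\FF_q$.
By class field theory, the minimal number $d$ of generators of $G = \Gal(\Omega/K)$ is the 2-rank of the ideal class group of $K$, respectively of $\Jac(X)(\FF_q)$.
We assume that
\begin{equation}\label{hyp}
  d \geq 500, \qquad \text{and } d \geq [K:\QQ] \text{ if $K$ is a number field.}
\end{equation}
Let $K_j$ be the fixed field of $\Phi^j(G)$, and put
\[
  I_j = [K_j:K], \qquad J = \bigcup_{j \geq 0} \,[I_j^2, I_j^3] .
\]

Fix a finite cyclic extension $E/K$ that is totally ramified at some finite place, and an element $\sigma \in \Gal(E/K)$.
The case $E = K$ is allowed.
A \emph{$\sigma$-place} is a finite place of $K$ that is unramified in $E$ and has Frobenius $\sigma$ there.
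Implied constants may depend on $K$ and $E$.

\begin{theorem}\label{tower}
  There is an infinite Galois extension $L/K$ inside $\Omega$, independent of $E$ and $\sigma$, with the following properties.
  \begin{enumerate}[(i)]
    \item As $y \to \infty$, there are $y^{1-o(1)}$ $\sigma$-places of norm at most $y$ whose residue degree in $L$ divides $8$.
    \item As $y \to \infty$ with $\log y \in J$, the same holds with $4$ in place of $8$.
  \end{enumerate}
  In the function field case, both statements remain true if only places of degree $\lfloor \log_q y \rfloor$ are counted.
\end{theorem}

For number fields we use the following form of the Chebotarev density theorem.
It is well suited to class field towers, because its range depends on the discriminant of the penultimate layer only.

\begin{theorem}[Weiss \cite{Weiss}; Thorner-Zaman \cite{TZ}, \S3]\label{WTZ}
  There is an absolute constant $c > 0$ with the following property.
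  Let $K''/K$ be a finite Galois extension of number fields and $C$ a conjugacy class of its group.
  Let $K'$ be an intermediate field such that $\Gal(K''/K')$ is abelian and meets $C$.
  Put $\Delta = 2Dmn^n$, where $n$ and $D$ are the degree and absolute discriminant of $K'$, and $m$ is the largest norm of the conductor of a character of $\Gal(K''/K')$.
  Then for $y \geq \Delta^c$, at least
  \[
    \frac{y}{\Delta^{c}\,[K'':K]\log y}
  \]
  primes of $K$ of norm at most $y$ are unramified in $K''$ with Frobenius class $C$.
\end{theorem}

\begin{lemma}\label{presentation}
  The group $G$ has a presentation with $d$ generators and at most $2d$ relations.
\end{lemma}

\begin{proof}
  For a number field, a theorem of Shafarevich bounds the number of relations by $d$ plus the number of archimedean places (\cite{Koch}, Chapter 11).
  This is at most $2d$ by \eqref{hyp}.

  For a curve, let $\Pi$ be the maximal pro-2 quotient of $\pi_1(X)$, and take cohomology with coefficients in $\FF_2$.
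  Then $H^1(\Pi) = H^1(X)$, and $H^2(\Pi)$ embeds in $H^2(X)$.
  Let $\overline X$ be the base change of $X$ to $\overline{\FF}_q$.
  The invariants and coinvariants of Frobenius on $H^1(\overline X)$ have a common dimension $e$, and $\dim H^2(\overline X) \leq 1$.
  The Hochschild-Serre spectral sequence gives $\dim H^1(X) = e+1$ and $\dim H^2(X) \leq e+1$.
  The Frobenius at $\infty$ is nontrivial on the quadratic constant field extension, so it can be taken as one of the $e+1$ generators of $\Pi$.
  Setting it equal to 1 leaves a presentation of $G$ with $e = d$ generators and at most $d+1$ relations.
\end{proof}

We may thus write $G$ as the quotient of a free pro-2 group $F$ of rank $d$ by the normal closure of a set $R_0$ with $\#R_0 \leq 2d$.
Since $d$ is minimal, $R_0 \subset \Phi(F)$.
By Theorem \ref{infinite} the group $G$ is infinite, so $I_j \to \infty$.

\begin{lemma}\label{count}
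  As $i \to \infty$, uniformly for $\log y \geq I_i^2$, there are $y^{1-o(1)}$ $\sigma$-places of norm at most $y$ that split completely in $K_{i+1}$.
  In the function field case they may be taken of degree $\lfloor \log_q y \rfloor$.
\end{lemma}

\begin{proof}
  Only the lower bound needs proof.
  Put $K'' = EK_{i+1}$.
  Since $E/K$ is totally ramified at some place and $K_{i+1}/K$ is unramified,
  \[
    \Gal(K''/K) = \Gal(E/K) \times \Gal(K_{i+1}/K) .
  \]
  We must count the places whose Frobenius is the central element $(\sigma,1)$.
  By Lemma \ref{growth}, $\log [K'':K] = O(I_i)$, so $[K'':K] = y^{o(1)}$.

  Let $K$ be a function field.
  Then $K''$ has constant field $\FF_q$, as $K''/K_{i+1}$ is totally ramified at some place.
  Its genus is $O([K'':K])$, as $K''/E$ is unramified.
  By the Chebotarev theorem for function fields (\cite{FJ}, Prop.\ 6.4.8), the number of places of degree $n$ with Frobenius $(\sigma,1)$ is
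  \[
    \frac{q^n}{n[K'':K]} + O(q^{n/2}) ,
  \]
  uniformly in $i$.
  For $n = \lfloor \log_q y \rfloor$ this is $y^{1-o(1)}$.

  Let $K$ be a number field.
  The group $\Gal(K''/K_i)$ is abelian and contains $(\sigma,1)$, so Theorem \ref{WTZ} applies with $K' = K_i$.
  Since $K_i/K$ is unramified, the degree of $K_i$ and the logarithm of its absolute discriminant are $O(I_i)$.
  Each character of $\Gal(K''/K_i)$ is the product of an unramified character and the restriction of a character of $\Gal(E/K)$.
  Its conductor therefore divides the extension to $K_i$ of the conductor of $E/K$, which gives $\log m = O(I_i)$.
  Hence $\log \Delta = O(I_i \log I_i) = o(\log y)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
  Choose $c_K \geq 1$ such that, for every $y > 0$, at most $c_Ky$ finite places of $K$ have norm at most $y$.
  Put $y_j = M_j/c_K$.
  By Lemma \ref{growth},
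  \begin{equation}\label{range}
    \log y_{i+2} \geq I_i^3 \qquad \text{for all large } i .
  \end{equation}
  Choose a Frobenius element $\Fr_v \in G$ for each finite place $v$.
  For each $j \geq 1$ and each $v$ with $Nv \leq y_j$, take the least positive power of $\Fr_v$ that lies in $\Phi^{j+1}(G)$, and lift it to $\Phi^{j+1}(F)$.
  For fixed $j$ these lifts form a set $R_j$ with at most $M_j$ elements.
  By Theorem \ref{infinite}, the resulting quotient $\Gamma$ of $G$ is infinite.
  Let $L \subset \Omega$ be the field with $\Gal(L/K) = \Gamma$.
  By construction,
  \begin{equation}\label{killed}
    Nv \leq y_j \ \text{ and } \ \Fr_v^{\,f} \in \Phi^{j+1}(G)
    \quad \Longrightarrow \quad
    \Fr_v^{\,f} = 1 \text{ in } \Gamma .
  \end{equation}
  If $v$ splits completely in $K_{i+1}$, then $\Fr_v \in \Phi^{i+1}(G)$, and so
  \begin{equation}\label{powers}
    \Fr_v^4 \in \Phi^{i+3}(G), \qquad \Fr_v^8 \in \Phi^{i+4}(G) .
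  \end{equation}

  For (i), let $y$ be large and choose $i$ with $I_i^2 \leq \log y < I_{i+1}^2$.
  Then $y \leq y_{i+3}$ by \eqref{range}.
  By \eqref{powers} and by \eqref{killed} with $j = i+3$, every place counted in Lemma \ref{count} has residue degree dividing 8 in $L$.

  For (ii), choose $i$ with $I_i^2 \leq \log y \leq I_i^3$.
  Now $y \leq y_{i+2}$, so \eqref{killed} applies with $j = i+2$, and the same places have residue degree dividing 4.
\end{proof}

\section{Split Places and Rational Points}\label{sec split}

We now remove the bounded residue degrees by a base change.

\begin{theorem}\label{main}
  Let $k$ be $\QQ$ or $\FF_q(t)$, where $q$ is any prime power.
  There are an abelian extension $E/k$ of degree $16$ and an infinite unramified Galois pro-$2$ extension $\widetilde L/E$ such that
  \[
    \pi_{\widetilde L/E}(x) \geq x^{1/8 - o(1)}
  \]
  as $x \to \infty$, and
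  \[
    \pi_{\widetilde L/E}(x) \geq x^{1/4 - o(1)}
  \]
  as $x \to \infty$ in a set of upper logarithmic density one.
  If $k = \FF_q(t)$, then $\widetilde L$ has constant field $\FF_q$.
\end{theorem}

\begin{proof}
  We first choose a quadratic extension $K/k$ satisfying \eqref{hyp}.
  Let $p_1,\ldots,p_{500}$ be distinct primes congruent to 1 modulo 4 if $k = \QQ$, and distinct monic irreducible polynomials of even degree otherwise.
  Put $K = k(z)$, where
  \[
    z^2 = -\prod_i p_i, \qquad z^2 = t\prod_i p_i, \qquad \text{or} \qquad z^2 + z = t + \sum_i \frac 1{p_i} ,
  \]
  according as $k = \QQ$, $q$ is odd, or $q$ is even.
  In the last two cases the pole of $t$ ramifies in $K$, and we let $\infty$ be the rational point above it.
  Adjoining a root of $z_i^2 = p_i$, or of $z_i^2 + z_i = 1/p_i$ if $q$ is even, gives an unramified quadratic extension of $K$ in which the place at infinity splits.
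  These 500 extensions are independent, so \eqref{hyp} holds.

  Next take a cyclic extension $E_0/k$ of degree 8 that is totally ramified at a prime $\ell$ unramified in $K$.
  For $k = \QQ$, use a subfield of $\QQ(\zeta_\ell)$ with $\ell \equiv 1 \bmod 8$.
  For $q$ odd, use a subfield of the Carlitz cyclotomic field of a prime $\ell$ of even degree.
  For $q$ even, use the Artin-Schreier-Witt extension of the vector $(1/\ell,0,0)$.
  Then $E = KE_0$ is cyclic of degree 8 over $K$ and totally ramified at the places above $\ell$.

  Let $L$ be the field of Theorem \ref{tower}, and put $\widetilde L = EL$.
  This field is unramified over $E$ and totally ramified over $L$ above $\ell$.
  So $\Gal(\widetilde L/E) \cong \Gal(L/K)$, and in the function field case no constants are added.

  Let $f$ be 4 or 8, and let $\sigma \in \Gal(E/K)$ have order $f$.
  Suppose that $v$ is a $\sigma$-place whose residue degree in $L$ divides $f$.
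  A place of $E$ above $v$ has norm $Nv^f$, and its Frobenius in $\widetilde L$ restricts on $L$ to a conjugate of $\Fr_v^{\,f} = 1$.
  It therefore splits completely in $\widetilde L$.
  Theorem \ref{tower} with $y = x^{1/f}$ now gives the first estimate as $x \to \infty$, and the second for $\frac 14 \log x \in J$.
  Since $I_j \to \infty$, the latter $x$ form a set of upper logarithmic density one.
\end{proof}

\begin{corollary}\label{curves}
  Let $X/\FF_q$ be a curve with a rational point, such that $\Jac(X)(\FF_q)$ has $2$-rank at least $500$.
  Then $X$ is the base of an infinite tower of geometrically irreducible \'etale Galois covers over $\FF_q$ with
  \[
    \lambda(q^{8n}) \geq q^{n - o(n)}
  \]
  as $n \to \infty$, and $\lambda(q^{4n}) \geq q^{n-o(n)}$ as $n \to \infty$ in a set of upper density one.
\end{corollary}

\begin{proof}
  Apply Theorem \ref{tower} with $E = K = \FF_q(X)$, and let the curves $X_j$ correspond to an increasing sequence of finite Galois extensions of $K$ with union $L$.
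  If $X_j \to X$ has degree $e_j$, then $g(X_j) - 1 = e_j(g(X)-1)$.
  A place of degree $n$ whose residue degree in $L$ divides $f$ lies below $ne_j$ points of $X_j(\FF_{q^{fn}})$.
  So it contributes $n/(g(X)-1)$ to $\lambda(q^{fn})$.
  There are $q^{n-o(n)}$ such places for $f = 8$, and also for $f = 4$ when $n \log q \in J$.
\end{proof}

The proof of Theorem \ref{main} provides such a curve $X$ over every finite field.
Viewing its tower over $\FF_{q^8}$ gives the statement about eighth powers made in the abstract.
Other examples are the $\FF_q$-maximal curves of genus $g \geq 250$ in odd characteristic, for which $\Jac(X)(\FF_q) \cong (\ZZ/(q^{1/2}+1)\ZZ)^{2g}$.
These include the Ree curves and Skabelund's covers of them, over their fields of maximality.

Finally, let $\phi_m$ denote the Tsfasman-Vl\u{a}du\c{t} invariants of $\widetilde L$ \cite{TV}.
Thus $\phi_m$ is the limiting ratio of the number of places of norm $m$ to the genus in the finite layers, where the genus of a number field is half the logarithm of its absolute discriminant.
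The zeta function of $\widetilde L$ is the product $\prod_m (1-m^{-s})^{-\phi_m}$.
It converges for real $s \geq 1/2$, under the generalized Riemann hypothesis in the number field case.

\begin{corollary}
  The Euler product for the zeta function of $\widetilde L$ diverges for $0 < s < 1/4$.
\end{corollary}

\begin{proof}
  Since $\widetilde L/E$ is unramified, each completely split place of norm $m$ contributes a fixed amount $\kappa > 0$ to $\phi_m$.
  Hence $\sum_{m \leq x} \phi_m m^{-s} \geq \kappa x^{-s}\pi_{\widetilde L/E}(x)$, which is unbounded by Theorem \ref{main}.
\end{proof}

\begin{remark*}
  By Theorem \ref{main} and Ihara's inequality, the supremum over infinite unramified Galois extensions of
  \[
    \limsup_{x \to \infty} \frac{\log \pi_{L/K}(x)}{\log x}
  \]
  lies between $1/4$ and $1/2$, the upper bound being conditional for number fields.
  We do not know its value.
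  To obtain $1/2$ by the argument above one would need residue degree 2 in Theorem \ref{tower}, and this would require $M_j$, rather than $M_{j+1}$, to exceed every power of $I_j$.
\end{remark*}

\end{document}
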